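# The rate of collapse of Calabi–Yau fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ricci-flat Kähler metrics in the classes $f^*[\omega_X]+t[\omega_M]$ collapse to the base of the fibration $f:M\to X$ as $t\to0$. We prove that the Gromov–Hausdorff distance to the limit lies between $c\sqrt t$ and $C\sqrt t\,\log^2(1/t)$. The singular fibres are arbitrary, the base may be singular, and projectivity is not assumed. In the projective case we also strengthen Székelyhidi's dimension bound for the discriminant to finiteness of its codimension-two Hausdorff measure.

## 1. Introduction

Let $(M,\omega_M)$ be a compact connected Kähler manifold of dimension $m$ with $c_1(M)=0$ in $H^2(M,\mathbb R)$. Let $\mu$ be its Ricci-flat volume form of mass one. Let $f:M\to X$ be a holomorphic surjection with connected fibres onto a normal compact Kähler space $(X,\omega_X)$ of dimension $n\ge1$.

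Fix a proper analytic subset $D\subset X$ containing the singular points of $X$ and the critical values of $f$. Put $X^\circ=X\setminus D$, $M^\circ=f^{-1}(X^\circ)$, $\theta=f^*\omega_X$ and $\nu=f_*\mu$. Let
$$\omega_t=\theta+t\omega_M+dd^c\psi_t,\qquad \int_M\psi_t\,d\mu=0,$$
be Yau's Ricci-flat metrics, with distance functions $d_t$.

The limit is the Song–Tian metric $\omega_0=\omega_X+dd^c\psi_0$ [ST, To2]. It is a Kähler metric on $X^\circ$, the function $\psi_0$ is bounded, and $\omega_0^n=V_X\nu$ with $V_X=\int_X\omega_X^n$. We normalize $\int\psi_0\,d\nu=0$ and write $(Z,d_Z)$ for the metric completion of $(X^\circ,\omega_0)$. The *projective case* means that $[\omega_M]$ and $[\omega_X]$ are classes of ample line bundles.

### Previous results

Song–Tian–Zhang [STZ] proved that $(M,d_t)\to Z$ in the Gromov–Hausdorff sense. In the projective case, Székelyhidi [Sz] proved:

* the identity of $X^\circ$ extends to a homeomorphism $Z\to X$;
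* $(Z,d_Z,\nu)$ is an $RCD(0,2n)$ space;
* $\dim_{\mathcal H}D\le 2n-2$ and $\dim_{\mathcal H}X^{\rm sing}\le2n-4$ with respect to $d_Z$.

For a smooth base, Li–Tosatti [LT2] had earlier obtained a codimension-two measure estimate for the Cheeger–Colding singular set.

Since [Sz], Gromov–Hausdorff convergence has been proved for the Kähler–Ricci flow by Lee–Tosatti–Zhang [LTZ], and for constant scalar curvature Kähler metrics by Fong–Liu [FL]. Guo–Song–Sturm [GSS1, GSS2] proved stability of distances in a fixed Kähler class, and RCD and bi-Hölder theorems on klt spaces.

I know of no previous rate of convergence for general fibrations. Quantitative descriptions come from gluing, for elliptic K3 surfaces [GW, CVZ] and Lefschetz K3-fibred threefolds [Li1]. Hein–Tosatti [HT] proved smooth convergence on compact subsets of $M^\circ$. Even there, and even for torus fibres, Tosatti's ICM survey [To3, §3.3] records that the base term converges "at an unknown rate".

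### New results

Fix $L:X\to[1,\infty]$ such that $e^{-L}$ is smooth and locally comparable to $\sum|g_j|^2$, where the $g_j$ generate the ideal of $D$. Thus $L$ grows like $\log(1/\operatorname{dist}(\cdot,D))$. We identify functions and forms on $X$ with their pullbacks.

Throughout, $0<t\le 1/10$ and $\ell=\log(1/t)$. Constants $c,C>0$ depend only on the fixed data.

**Theorem A.**

1. On $M^\circ$ we have $-Ct\ell^2\le\psi_t-\psi_0\le Ct(\ell^2+L)$.
2. For all $x,x'\in M^\circ$,
$$\big|d_t(x,x')-d_Z(f(x),f(x'))\big|\le C\sqrt t\,\big(\ell+L(x)+L(x')\big)^2 .$$
3. We have $d_{GH}((M,d_t),Z)\le C\sqrt t\,\ell^2$. If $n<m$, then also $d_{GH}((M,d_t),Z)\ge c\sqrt t$ for all small $t$.

So the exponent of convergence is exactly $1/2$ for every collapsing fibration.

**Corollary.** For every compact $K\subset M^\circ$, $j\ge 0$ and $\varepsilon>0$,
$$\|\omega_t-f^*\omega_0\|_{C^j(K,\omega_M)}\le C_{K,j,\varepsilon}\,t^{1-\varepsilon}.$$

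This follows by interpolating between A(1) and the uniform local $C^j$ bounds for $\omega_t$, which hold for all $j$ by [HT] (by [CT] if $n=m$). For $n<m$ the exponent cannot exceed $1$, since $\omega_t$ has class $t[\omega_M]$ on the fibres.

**Theorem B.** In the projective case, identify $Z$ with $X$ by [Sz]. Then:

1. $\mathcal H^{2n-2}_{d_Z}(D)<\infty$.
2. $\nu\{d_Z(\cdot,D)<r\}\le Cr^2\log(1/r)$ for $0<r\le1/2$.
3. Let $\varpi$ be the modulus of continuity of the identity $(X,\omega_X)\to Z$. For every $K\ge1$,
$$\sup_{M\times M}|d_t-f^*d_Z|\le C_K\sqrt t\,\ell^2+2\varpi(t^K).$$

Part (1) is sharp when $D$ contains a divisor, because $Z\to(X,\omega_X)$ is Lipschitz. In (3) the last term can be dropped whenever $\varpi$ is a Hölder modulus.

Theorem A uses neither [STZ] nor [Sz]. Theorem B uses the homeomorphism and the RCD property from [Sz]. I do not improve the bound on $X^{\rm sing}$, and I do not claim that the powers of the logarithms are optimal.

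### Method and credits

Section 3 proves logarithmic bounds on the fibres over a base of any dimension. For one-parameter families see [LT1, Li3]; the use of Bishop–Gromov to bound the diameter is from [LT1]. Treating a distance function through the inequality $du\wedge d^cu\le\omega$ follows [Li2], and this class of functions goes back to Dinh–Sibony [DS].

Section 4 proves A(1). It combines Schumacher's formula with a Green function bound, an idea of [BCS].

Section 5 shows that, when $\mathrm{Ric}\ge0$, a change of size $r^2$ in the potential increases distances by at most $r$ times a logarithm, in an averaged sense. The proof replaces geodesics by entropic interpolations, whose calculus is due to Léonard [Le] and Gigli–Tamanini [GT].

## 2. Preliminaries

We take $d^c=i(\bar\partial-\partial)$. Then $\operatorname{tr}_\omega dd^c$ is the Riemannian Laplacian, and
$$(du\wedge d^cu)(v,Jv)=du(v)^2+du(Jv)^2,\qquad dd^c\varphi(v,Jv)=\nabla^2\varphi(v,v)+\nabla^2\varphi(Jv,Jv).$$
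In particular $|\nabla u|\le1$ is equivalent to $du\wedge d^cu\le\omega$.

Put $k=m-n$, $\chi=f^*\omega_0$ and $\phi_t=\psi_t-\psi_0$, so that $\omega_t=\chi+t\omega_M+dd^c\phi_t$. We write $\operatorname{av}_B$ for the average over $B$, and $u_\tau(x)=\operatorname{av}_{B(x,\tau)}u$.

### Quoted facts

**(F1)** $|\psi_t|\le C$ [DP, EGZ], $\theta\le C\omega_t$ [To2], and $\operatorname{diam}(M,d_t)\le C$ [To1].

**(F2)** On each compact subset of $M^\circ$, the metric $\omega_t$ is uniformly equivalent to $\theta+t\omega_M$. There $\omega_t\to\chi$ uniformly, and $\chi\le(1+o(1))\omega_t$. See [To2, TWY], and [CT] if $k=0$.

On closed manifolds with $\mathrm{Ric}\ge0$ and normalized volume we use standard comparison geometry [CC, LY, SC]. This includes Bishop–Gromov, the Sobolev inequality, the mean value and gradient estimates, and the $L^1$ Poincaré inequality on balls. The last gives $\|u-u_\tau\|_1\le C\tau\|\nabla u\|_1$. We also use cutoff functions at scale $\tau$ with $|\Delta\zeta|\le C\tau^{-2}$.

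In real dimension at most $2m$, with $p=m+2$, the Green function bounds give
$$\Delta u\ge-g,\quad g\ge0\quad\Longrightarrow\quad \sup u\le\operatorname{av}u+C(m)\operatorname{diam}^2\|g\|_p. \tag{2.1}$$
Bishop–Gromov and the integrability of $e^{cL}$ give
$$\mu(B_t(x,r))\ge cr^{2m}\quad(r\le1),\qquad \mu\{L\ge\lambda\}\le Ce^{-c\lambda}. \tag{2.2}$$

### Fibre integrals

For $y\in X^\circ$ let $F_y=f^{-1}(y)$ and $V=\int_{F_y}\omega_M^k$. Disintegrate $\mu=\int\mu_y\,d\nu(y)$. By adjunction, $\mu_y$ is the Ricci-flat probability volume form on $F_y$.

Let $\alpha$ be a closed real $(1,1)$-form on $M^\circ$ that is positive on the fibres. For $\xi\in T_yX$ let $\tilde\xi$ be its lift that is $\alpha$-orthogonal to $F_y$. Contracting with $\tilde\xi$ and $J\tilde\xi$ gives, for smooth $u$,
$$f_*(\alpha^{k+1})(\xi,J\xi)=(k+1)\int_{F_y}\alpha(\tilde\xi,J\tilde\xi)\,\alpha^k,\qquad \xi\big(f_*(u\alpha^k)\big)=\int_{F_y}du(\tilde\xi)\,\alpha^k. \tag{2.3}$$
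On $X^\circ$ set
$$\eta=\frac{f_*(\omega_M^{k+1})}{(k+1)V}\ge0,\qquad \omega_{WP}=\mathrm{Ric}(\omega_0).$$

In local embeddings of $X$, the $n\times n$ minors of $df$ have no common zero on $M^\circ$. By the Nullstellensatz, the nonzero eigenvalues of $\theta$ with respect to $\omega_M$ therefore lie in $[e^{-CL},C]$. By the quantitative implicit function theorem, $(F_y,\omega_M)$ has curvature bounded by $e^{CL(y)}$ and injectivity radius at least $e^{-CL(y)}$. The eigenvalue bound also gives
$$\mu_y\le e^{CL}\omega_M^k,\qquad \Big|\log\frac{\omega_0^n}{\omega_X^n}\Big|\le CL,\qquad \eta\le e^{CL}\omega_X,\qquad \omega_0\le e^{CL}\omega_X. \tag{2.4}$$
The last inequality follows from the second and from $\omega_X\le C\omega_0$, which holds by (F1) and (F2).

**Lemma 2.1.** There are a constant $C_0$ and a smooth function $\Lambda\ge1$ on $X^\circ$, with $cL\le\Lambda\le CL$, such that
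$$\beta:=C_0\omega_0-dd^c\Lambda\ \ge\ \eta+\omega_{WP}.$$

*Proof.* Blow up $D$ and resolve singularities. This gives $X'\to X$, an isomorphism over $X^\circ$. In the standard way, $X'$ carries a Kähler form that equals $\omega'=b_0\omega_X-dd^cL'$ on $X^\circ$. Here $L'=-\log|s'|\ge1$, where $s'$ defines an effective divisor whose support is the preimage of $D$. The functions $L'$ and $L$ are comparable.

By (2.4) and the Nullstellensatz, $|\log(\omega_0^n/\omega'^n)|\le CL$. Moreover
$$\omega_{WP}=\mathrm{Ric}(\omega')-\tfrac12dd^c\log(\omega_0^n/\omega'^n).$$

The form $\eta$ extends to a closed positive current on $X'$: push $\omega_M^{k+1}$ forward from the closure of the graph of $f|_{M^\circ}$ in $M\times X'$. So $\eta$ is a smooth form on $X'$ plus $dd^cq$, where $q\le0$ is quasi-plurisubharmonic and smooth on $X^\circ$.

Since $e^{-cq}$ is integrable, Jensen's inequality shows that the mean of $q$ on a small coordinate ball of radius $\delta$ is at least $-C\log(1/\delta)$. Centre the ball at $y$ and take $\delta=e^{-KL(y)}$ with $K$ large. By the bound on $\eta$ in (2.4), this mean differs from $q(y)$ by at most $C$. Thus $|q|\le CL$.

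Hence $\eta+\omega_{WP}\le C\omega'+dd^cq'$ with $|q'|\le CL$. Take $\Lambda=K'L'-q'+K'b_0(\psi_0-\inf\psi_0)$ and $C_0=K'b_0$, with $K'$ large. ∎

By (F1), $e^{-L}$ is uniformly Lipschitz for $d_t$, and by (2.4) we have $\chi\le e^{CL}\omega_t$. Following a minimizing geodesic, we find a constant $K_1\ge1$ such that
$$\Lambda(x)\le\lambda,\quad d_t(x,z)\le e^{-K_1\lambda}\quad\Longrightarrow\quad\Lambda(z)\le K_1\lambda,\quad d_Z(f(x),f(z))\le e^{-\lambda}. \tag{2.5}$$

## 3. Logarithmic estimates on the fibres

Let $\omega_{SF}=\omega_M+dd^c\rho$ be the form on $M^\circ$ whose restrictions to the fibres are the Ricci-flat Kähler metrics. Normalize $\rho$ by
$$\int_{F_y}\rho\sum_{j=0}^k\omega_{SF}^j\wedge\omega_M^{k-j}=0.$$
Then $\rho$ is smooth, it vanishes somewhere on each fibre, and
$$f_*(\omega_{SF}^{k+1})=(k+1)V\eta,\qquad \omega_{SF}^k|_{F_y}=V\mu_y,\qquad\chi^n\wedge\omega_{SF}^k=V_XV\mu. \tag{3.1}$$
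If $k=0$, then $\rho=0$ and this section is trivial. So assume $k\ge1$.

Fix $y\in X^\circ$ and write $F=F_y$, $\omega=\omega_M|_F$. Balls and averages refer to $\omega$. Call a Lipschitz function $u$ on $F$ *admissible* if $du\wedge d^cu\le\omega'$ almost everywhere for some smooth closed semipositive form $\omega'\in[\omega]$.

**Lemma 3.1.** Let $u$ be admissible.

(a) If $G$ is smooth and $\omega_G=\omega+dd^cG\ge0$, then
$$\Big|\int_Fu\,(\omega_G^k-\omega^k)\Big|\le kV\sqrt{\operatorname{osc}G}.$$

(b) Suppose $\int_Fu\,\omega^k=0$. Let $\lambda\ge\Lambda(y)$ and $\delta=e^{-K\lambda}$, with $K$ a large fixed constant. Then
$$\sup_{x\in F}\operatorname{av}_{B(x,\delta)}|u|\le C\sqrt\lambda,\qquad\int_F(|u|-C\sqrt\lambda)_+\,d\mu_y\le e^{-\lambda}.$$

*Proof.* (a) Put $T=\sum_{j<k}\omega_G^j\wedge\omega^{k-1-j}$. The integral equals $-\int du\wedge d^cG\wedge T$. Apply Cauchy–Schwarz, using $\int du\wedge d^cu\wedge T\le kV$ and
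$$\int dG\wedge d^cG\wedge T=\int(G-\inf G)(\omega-\omega_G)\wedge T\le kV\operatorname{osc}G.$$

(b) For large $K$, balls of radius $10\delta$ in $F$ are $2$-bi-Lipschitz to Euclidean balls.

Given $x\in F$, take a chart $z$ of $M$ of fixed size centred at $x$, and a fixed cutoff $\zeta$. Put $G=\varepsilon_0\zeta\log(|z|^2+\delta^2)$ with $\varepsilon_0$ small and fixed. Then $\omega_G\ge0$ and $\operatorname{osc}G\le C\lambda$. On $B=B(x,\delta)$ we have $\omega_G\ge c\delta^{-2}\omega$. Consequently
$$\delta^2\operatorname{av}_B|\nabla u|^2\le C\int_F\omega'\wedge\omega_G^{k-1}=CV.$$
By the Poincaré inequality, $\operatorname{av}_B|u-u_\delta(x)|\le C_1$.

The function $w=(R-|u-u_\delta(x)|)_+$ is admissible. By (a),
$$R-C_1\le\operatorname{av}_Bw\le C\int_Fw\,\omega_G^k\le C_2R\operatorname{vol}\{|u-u_\delta(x)|<R\}+C_2\sqrt\lambda .$$
Take $R=2C_1+2C_2\sqrt\lambda$. Then $\operatorname{vol}\{|u-u_\delta(x)|<R\}\ge1/(2C_2)$ for every $x$.

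The volume of $F$ is fixed, so a $2R$-separated subset of the range of $u_\delta$ has boundedly many elements. This range is an interval, because $F$ is connected. Hence $\operatorname{osc}u_\delta\le C\sqrt\lambda$.

Finally, $\int|u-u_\delta|\,\omega^k\le C\delta\int|\nabla u|\,\omega^k\le C\delta$, with $C$ independent of $K$. So $|u_\delta|\le C\sqrt\lambda$, which gives the first claim. By (2.4), $\int|u-u_\delta|\,d\mu_y\le e^{-\lambda}$ for large $K$, which gives the second. ∎

**Proposition 3.2.** We have $\operatorname{diam}(F_y,\omega_{SF})^2\le C\Lambda(y)$ and $|\rho|\le C\Lambda$. Every smooth $\omega$-plurisubharmonic function $\varphi$ on $F_y$ satisfies
$$\sup\varphi-\int\varphi\,d\mu_y\le C\Lambda(y),\qquad\sup\varphi-\frac1V\int\varphi\,\omega^k\le C\Lambda(y). \tag{3.2}$$

*Proof.* Let $x_0,x_1$ realize the diameter $R$ of $\omega_{SF}$. The function $u=d_{SF}(x_0,\cdot)-\text{const}$, normalized to have mean zero, is admissible. So $\int|u|\,d\mu_y\le C\sqrt\Lambda$. On one of the $\omega_{SF}$-balls of radius $R/4$ about $x_0,x_1$ we have $|u|\ge R/4$. By Bishop–Gromov each ball has $\mu_y$-measure at least $4^{-2k}$. Thus $R\le C\sqrt\Lambda$.

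Next let $A=\max(1,\operatorname{osc}_F\rho)$. On $F$,
$$d\rho\wedge d^c\rho\le A\omega+\tfrac12dd^c(\rho-\inf\rho)^2,$$
so $\rho/\sqrt A$ is admissible. Let $\rho'$ be $\rho$ minus its $\omega^k$-mean. Since $\Delta_\omega\rho'\ge-k$, the mean value inequality on $B(x,\delta)$ and Lemma 3.1(b) give $\sup\rho'\le C\sqrt{A\Lambda}$. Since $\Delta_{SF}\rho'\le k$, (2.1) gives
$$\inf\rho'\ge\int\rho'\,d\mu_y-C\Lambda\ge-C\sqrt{A\Lambda}-C\Lambda .$$
Hence $A\le C\Lambda$.

The first inequality in (3.2) now follows from (2.1) applied to $\varphi-\rho$. For the second, integrate by parts:
$$\Big|\int\varphi\,(\omega_{SF}^k-\omega^k)\Big|=\Big|\int\rho\,(\omega_\varphi-\omega)\wedge\sum_{j<k}\omega_{SF}^j\wedge\omega^{k-1-j}\Big|\le C\Lambda.\qquad∎$$

**Lemma 3.3.** We have $\omega_{WP}\ge0$, and $\omega_{SF}+C\Lambda\,\omega_{WP}\ge0$ on $M^\circ$.

*Proof.* For $\xi\in T_yX$ let $\tilde\xi$ be the $\omega_{SF}$-horizontal lift, and put $c_\xi=\omega_{SF}(\tilde\xi,J\tilde\xi)$. By (3.1), the metric that $\omega_{SF}$ induces on the relative canonical bundle has curvature $f^*\omega_{WP}$.

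Schumacher's formula ([Sch]; see [BCS] for Ricci-flat fibres) says that on $F_y$ the function $2\omega_{WP}(\xi,J\xi)-\Delta_{SF}c_\xi$ is a positive constant times $|\bar\partial\tilde\xi^{1,0}|^2$. Integrating gives $\omega_{WP}\ge0$.

By (2.3) and (3.1), $\int c_\xi\,d\mu_y=\eta(\xi,J\xi)\ge0$. So (2.1) and the diameter bound give $c_\xi\ge-C\Lambda\,\omega_{WP}(\xi,J\xi)$. This proves the lemma, since horizontal and vertical vectors are $\omega_{SF}$-orthogonal. ∎

## 4. The potentials: proof of Theorem A(1)

Since $\phi=\phi_t$ is uniformly bounded, we may assume $t$ is small. Expanding $\int(\theta+t\omega_M)^m$ and using (3.1),
$$\omega_t^m=(1+\kappa_t)\binom mn t^k\,\chi^n\wedge\omega_{SF}^k,\qquad0\le\kappa_t\le Ct. \tag{4.1}$$

Put $\lambda=K_0\ell$, with $K_0\ge1$ so large that $\mu\{\Lambda\ge\lambda\}^{1/p}\le Ct$. Let $U=\{\Lambda<4\lambda\}$. By Lemmas 2.1 and 3.3 there is a constant $A_0$ with
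$$\sigma:=\omega_{SF}+A_0\lambda\beta\ge0\quad\text{on }U.$$
For a large constant $A\ge A_0$ define
$$H=At\lambda(2\lambda-\Lambda),\qquad\text{so that}\qquad dd^cH=At\lambda(\beta-C_0\omega_0).$$

Suppose $|w_1-w_2|\le Ct\Lambda$, and $A$ is large compared with this $C$. Define $[w_1,w_2]$ to be $\max(w_1+H,w_2)$ on $U$ and $w_2$ elsewhere. This function equals $w_1+H$ on $\{\Lambda\le\lambda\}$ and $w_2$ on $\{\Lambda\ge3\lambda\}$. It satisfies
$$w_2\le[w_1,w_2]\le w_2+3At\lambda^2. \tag{4.2}$$

**Lower bound.** Let $w=[t\rho,0]$. On $U$,
$$\chi+t\omega_M+dd^c(t\rho+H)\ge(1-AC_0t\lambda)\chi+t\sigma\ge0.$$
By (4.1), the $m$-th power of this form is at least $(1-Ct\lambda)\omega_t^m$. So its $\omega_t$-trace is at least $m-Ct\lambda$. Also $\chi+t\omega_M\ge0$.

Thus $w-\phi$ extends to a bounded $\omega_t$-plurisubharmonic function on $M$, and
$$\Delta_{\omega_t}(w-\phi)\ge-Ct\lambda-m\mathbf 1_{\{\Lambda\ge\lambda\}}.$$
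Now (2.1), (4.2) and $\int\phi\,d\mu=0$ give $w-\phi\le Ct\ell^2$. Therefore
$$\phi\ge-Ct\ell^2,\qquad\|\phi\|_{L^1(\mu)}\le Ct\ell^2. \tag{4.3}$$

**Upper bound.** On $X^\circ$ define
$$q_1=\int_{F_y}(\phi-t\rho)\,d\mu_y,\qquad q_2=\frac1V\int_{F_y}\phi\,\omega_M^k-(k+1)t\Lambda .$$
The function $\phi/t$ is $\omega_M$-plurisubharmonic on each fibre. So Proposition 3.2 gives
$$|q_1-q_2|\le Ct\Lambda,\qquad\phi\le q_2+Ct\Lambda. \tag{4.4}$$
From $dd^c\phi\ge-\chi-t\omega_M$ and $\beta\ge\eta$ we get $dd^cq_2\ge-C\omega_0$ on $X^\circ$.

For $q_1$, fibre integration and (3.1) give
$$dd^cq_1=\frac1Vf_*(\omega_t\wedge\sigma^k)-\omega_0-(k+1)t\eta-kA_0t\lambda\beta. \tag{4.5}$$
We claim that on $U$ the first term on the right has $\omega_0$-trace at least $n$.

At a point over $U$ choose a $(1,0)$-coframe $\zeta_j$ such that, with $e_j=i\zeta_j\wedge\bar\zeta_j$,
$$\chi=\sum_{j\le n}e_j,\qquad\sigma=\sum_{j\le n}c_je_j+\sum_{j>n}e_j,\qquad c_j\ge0 .$$
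Let $g_j$ be the diagonal entries of $\omega_t$ in this coframe. Since $c_j\ge0$,
$$n\,\omega_t\wedge\sigma^k\wedge\chi^{n-1}\ge\Big(\sum_{j\le n}g_j\Big)\chi^n\wedge\omega_{SF}^k .$$
By (4.1) and Hadamard's inequality, $\prod g_j\ge t^k$. The arithmetic–geometric mean inequality then gives
$$\sum_{j\le n}g_j+t^{-1}\sum_{j>n}g_j\ge m.$$
The second term is the fibrewise trace of $\omega_t/t$ with respect to $\omega_{SF}$. These forms are cohomologous on $F_y$, so the $\mu_y$-mean of that term is $k$. The mean of the first term is therefore at least $n$, which proves the claim.

By (4.5), $\Delta_{\omega_0}q_1\ge-Ct\lambda\operatorname{tr}_{\omega_0}\beta$ on $U$, with $C$ independent of $A$. For large $A$ it follows that $\Delta_{\omega_0}(q_1+H)\ge-nAC_0t\lambda$ on $U$. Hence $q=[q_1,q_2]$ satisfies
$$\Delta_{\omega_0}q\ge-g,\qquad g=Ct\lambda+C\mathbf 1_{\{\Lambda\ge\lambda\}},$$
on $X^\circ$. Because $q\to-\infty$ along $D$, the function $q_+$ is Lipschitz with compact support in $X^\circ$. By (4.2)–(4.4), $\|q_+\|_{L^1(\nu)}\le Ct\ell^2$.

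The spaces $(M,\omega_s,\mu)$ satisfy the uniform Sobolev inequality
$$\|u\|_{2(m+1)/m}\le C(\|\nabla u\|_2+\|u\|_2).$$
Apply it to pullbacks and let $s\to0$. By (F2), the same inequality holds for compactly supported Lipschitz functions on $(X^\circ,\omega_0,\nu)$. Since $p>m+1$, Moser iteration gives
$$\sup q_+\le C(\|q_+\|_1+\|g\|_p)\le Ct\ell^2.$$
Finally, $\phi\le q_2+Ct\Lambda\le q+Ct\Lambda\le Ct(\ell^2+\Lambda)$. ∎

## 5. From potentials to distances

The following theorem does not involve the fibration. Its constant does not depend on a lower bound for the volume.

**Theorem 5.1.** Let $(N,\omega)$ be a compact connected Kähler manifold of dimension $m$ with $\mathrm{Ric}\ge0$, diameter at most $R$, distance $d$, and normalized volume $\mu$. Let $0<\delta\le\min(r,1/2)$. Let $\varphi$ be $\omega$-plurisubharmonic with $|\varphi|\le r^2$. Suppose that $u\in W^{1,2}(N)$ and a closed set $E$ satisfy
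$$du\wedge d^cu\le\omega+dd^c\varphi\ \text{ on }N\setminus E,\qquad\int_E|\nabla u|\,d\mu\le\delta^{2m+1}.$$
Then for all $x,y\in N$,
$$|u_\delta(x)-u_\delta(y)|\le d(x,y)+C(m,R)\,r\log(1/\delta).$$

*Proof.* All spatial integrals are taken against $\mu$.

**Step 1: small scales.** For $\tau\ge\delta$, Bishop–Gromov gives
$$\operatorname{av}_{B(z,\tau)}\mathbf 1_E|\nabla u|\le C\delta. \tag{5.1}$$
Taking traces in the hypothesis gives $\mathbf 1_{N\setminus E}|\nabla u|^2\le m+\Delta\varphi$ as measures. Test this against a cutoff function at scale $\tau$. With (5.1) we obtain $\operatorname{av}_{B(z,\tau)}|\nabla u|\le C(1+r/\tau)$.

So the mean oscillation of $u$ on $B(z,\tau)$ is at most $C(\tau+r)$. Summing over dyadic radii, and chaining balls along geodesics, gives
$$|u_\delta-u_r|\le Cr\log\tfrac1\delta,\qquad|u_r(z)-u_r(z')|\le C(r+d(z,z')),\qquad\operatorname{av}_{B(z,r)}|u-u_r|\le Cr. \tag{5.2}$$

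We may therefore assume $d(x,y)\ge4r$. Replace $(\omega,\varphi,u)$ by $(r^{-2}\omega,r^{-2}\varphi,r^{-1}u)$, and let $T\ge4$ be the new distance from $x$ to $y$. Then $|\varphi|\le1$ and $\delta T\le R$. Also (5.1) holds on unit balls, and the last two bounds in (5.2) hold with $r=1$. It suffices to prove
$$|u_1(x)-u_1(y)|\le T+C\log T. \tag{5.3}$$

**Step 2: the interpolation.** Let $P_s=e^{s\Delta}$ and $d_x=d(x,\cdot)$. For $0\le s\le T$ define
$$a=\log P_s(e^{-2d_x}),\qquad b=\log P_{T-s}(e^{-2d_y}),\qquad\varrho_s=e^{a+b}/I,$$
where $I=\int e^{a+b}$ is independent of $s$. Put
$$v=\nabla(b-a),\qquad Y=\nabla(a+b)=\nabla\log\varrho.$$
Then
$$\partial_sa=\Delta a+|\nabla a|^2,\qquad\partial_sb=-\Delta b-|\nabla b|^2,\qquad\partial_s\varrho+\operatorname{div}(\varrho v)=0 .$$
The estimate $|\nabla P_sF|\le P_s|\nabla F|$ gives $|\nabla a|,|\nabla b|\le2$. So $|v|,|Y|\le4$. Cover $N$ by unit balls with bounded overlap. Since $|Y|\le4$, we get
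$$\int g\varrho_s\le C\sup_z\operatorname{av}_{B(z,1)}g\qquad\text{for }g\ge0. \tag{5.4}$$

**Step 3: energy.** Put
$$\mathcal K=\frac12\int_0^T\!\!\int|v|^2\varrho\,ds,\qquad\mathcal M=\int d_x\varrho_0+\int d_y\varrho_T.$$
We claim that
$$\mathcal K\le T/2+C\log T,\qquad\mathcal M\le C\log T. \tag{5.5}$$

Integration by parts gives
$$\frac d{ds}\int(b-a)\varrho=\int(|\nabla a|^2+|\nabla b|^2)\varrho\ge\frac12\int|v|^2\varrho .$$
Hence $\mathcal K\le\int(a_0-b_0)\varrho_0+\int(b_T-a_T)\varrho_T$.

Now $a_0-b_0=-4d_x-\log\varrho_0-\log I$. Jensen's inequality gives $\int(-2d_x-\log\varrho_0)\varrho_0\le\log\int e^{-2d_x}$. By Bishop–Gromov, $\int e^{-2d_x}\le C\mu(B(x,1))$. Since $b_0$ is $2$-Lipschitz, $I\ge c\,e^{b_0(x)}\mu(B(x,1))$. Therefore
$$\int(a_0-b_0)\varrho_0\le-2\int d_x\varrho_0-b_0(x)+C .$$

Laplacian comparison gives $P_1(d_y^2)(y)\le4m$, so $P_1(e^{-2d_y})(y)\ge c$. The Li–Yau Harnack inequality then gives
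$$e^{b_0(x)}\ge T^{-m}e^{-T^2/(4(T-1))}P_1(e^{-2d_y})(y)\ge cT^{-m}e^{-T/4}.$$
Treating the other endpoint in the same way, we obtain
$$\mathcal K+2\mathcal M\le T/2+C\log T.$$
On the other hand, the continuity equation gives
$$T\le\int(d_x+d_y)\varrho_T\le\mathcal M+\int_0^T\!\!\int|v|\varrho\,ds\le\mathcal M+T/2+\mathcal K.$$
These two inequalities imply (5.5).

**Step 4: second derivatives.** Let $\bar s=\min(s,T-s)$. The Li–Yau inequality says that $\Delta a\ge-m/s$ and $\Delta b\ge-m/(T-s)$. Also $\int(\Delta a+\Delta b)\varrho=-\int|Y|^2\varrho\le0$. It follows that
$$\int|Y|^2\varrho\le\frac{2m}{\bar s},\qquad\Big|\int\varrho\,\Delta a\Big|\le\frac m{\bar s},\qquad\Big|\int\varrho\,\Delta b\Big|\le\frac m{\bar s}.$$

For any smooth $g$ we have $\frac d{ds}\int g\varrho=\int(\partial_sg-\Delta g-2\langle\nabla a,\nabla g\rangle)\varrho$. Take $g=\Delta a$ and use Bochner's formula. Arguing symmetrically for $b$, we get
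$$\frac d{ds}\int\varrho\,\Delta a\ge2\int|\nabla^2a|^2\varrho,\qquad-\frac d{ds}\int\varrho\,\Delta b\ge2\int|\nabla^2b|^2\varrho .$$

Put $Q=|\nabla^2a|+|\nabla^2b|$ and $\|Q\|_s^2=\int Q^2\varrho_s$. Then $\int_\tau^{T-\tau}\|Q\|_s^2\,ds\le C/\tau$. By Cauchy–Schwarz, the integral of $\|Q\|_s$ over each set $\{\tau\le\bar s\le2\tau\}$ is at most $C$. Summing dyadically,
$$\int_1^{T-1}\Big(\|Q\|_s+\int|Y|^2\varrho_s\Big)ds\le C\log T. \tag{5.6}$$

**Step 5: the potential term.** The bounded quasi-plurisubharmonic function $\varphi$ lies in $W^{1,2}$. Test $\Delta\varphi\ge-m$ against $(1+\varphi)\varrho_s$. Since $|Y|\le4$, this gives $\int|\nabla\varphi|^2\varrho_s\le C$.

Let $w$ be $v$ or $Jv$. Since $J$ is parallel, $|\nabla w|\le Q$. Also $|\nabla Y|\le Q$. Integrate by parts once, and a second time in the term containing $Y$. In the sense of distributions,
$$\int\nabla^2\varphi(w,w)\varrho=-\int\langle\nabla\varphi,\nabla_ww+(\operatorname{div}w)w\rangle\varrho+\int\varphi\operatorname{div}\big(\varrho\langle Y,w\rangle w\big).$$
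The right side is at most $C\|Q\|_s+C\int|Y|^2\varrho$ in absolute value.

Evaluate the inequality of currents $\mathbf 1_{N\setminus E}\,du\wedge d^cu\le\omega+dd^c\varphi$ on $(v,Jv)$, and integrate against $\varrho$. By (5.5) and (5.6),
$$\int_1^{T-1}\!\!\int_{N\setminus E}du(v)^2\varrho\,ds\le2\mathcal K+C\log T\le T+C\log T .$$
Off $E$ use $|du(v)|\le\frac12(1+du(v)^2)$. On $E$ use (5.1) and (5.4). Since $\delta T\le R$,
$$\Big|\int u\varrho_{T-1}-\int u\varrho_1\Big|\le\int_1^{T-1}\!\!\int|du(v)|\varrho\,ds\le T+C\log T.$$

Finally, by (5.2), (5.4), (5.5) and $|v|\le4$,
$$\Big|\int u\varrho_1-u_1(x)\Big|\le C+C\int d_x\varrho_1\le C+C(\mathcal M+4)\le C\log T.$$
The same holds at $y$ with $\varrho_{T-1}$. This proves (5.3). ∎

## 6. Proof of Theorem A(2) and A(3)

**Lemma 6.1.** Let $0<s\le t$ and $\lambda\ge\ell$. Let $h$ be bounded and locally Lipschitz on $X^\circ$. Suppose $\gamma\in C^\infty(X^\circ)$ satisfies
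$$dh\wedge d^ch\le\omega_0+dd^c\gamma,\qquad-Ct(\ell^2+\Lambda)\le\gamma\le Ct\ell^2.$$
Then for all $z,z'$ outside a set of $\mu$-measure at most $Ce^{-\lambda}$,
$$|h(f(z))-h(f(z'))|\le d_s(z,z')+C\sqrt t\,\lambda^2 .$$

*Proof.* Put $u=h\circ f$ and $\varphi_0=\gamma-\phi_s$. On $M^\circ$ we have $du\wedge d^cu\le\omega_s+dd^c\varphi_0$. Since $s\log^2s\le t\ell^2$, part A(1) shows that $\varphi_0$ obeys bounds of the same form as $\gamma$.

In particular $\varphi_0$ is bounded above, so it extends to an $\omega_s$-plurisubharmonic function on $M$. Taking traces gives $\int|\nabla u|_{\omega_s}^2d\mu\le m$. Since $M\setminus M^\circ$ is a proper analytic subset, $u\in W^{1,2}(M)$.

Set $\delta=e^{-2\lambda}$ and $E=M\setminus\{\Lambda<K\lambda\}$. For a large constant $K$, Cauchy–Schwarz and (2.2) give $\int_E|\nabla u|\,d\mu\le\delta^{2m+1}$. Choose $r=C\sqrt t\,\lambda\ge\delta$ such that $\varphi_0\le r^2$ everywhere and $\varphi_0\ge-r^2$ off $E$.

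Apply Theorem 5.1 on $(M,\omega_s)$ with $\varphi=\max(\varphi_0,-r^2)$. It gives the stated inequality for $u_\delta$ at all points. Since $\|u-u_\delta\|_1\le C\delta$, we have $|u-u_\delta|\le e^{-\lambda}\le t$ outside a set of measure at most $Ce^{-\lambda}$. ∎

### Proof of A(2)

Put $\lambda_0=\ell+\Lambda(x)+\Lambda(x')$. Let $B,B'$ be the closed $d_t$-balls of radius $e^{-K_1\lambda_0}\le t$ about $x,x'$. By (2.5) they are compact subsets of $M^\circ$, and their images lie within $d_Z$-distance $t$ of $f(x)$ and $f(x')$ respectively.

Take $\lambda=K\lambda_0$ with $K$ a large constant. Then $\Lambda\le\lambda$ on $B\cup B'$. By (2.2), no set of measure at most $Ce^{-\lambda}$ contains $B$ or $B'$.

*Lower bound for $d_t$.* Apply Lemma 6.1 with $s=t$, $\gamma=0$ and
$$h=\min\{d_Z(f(x),\cdot),\,d_Z(f(x),f(x'))\}.$$
Choosing $z\in B$ and $z'\in B'$ outside the exceptional set gives
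$$d_Z(f(x),f(x'))\le d_t(x,x')+C\sqrt t\,\lambda^2 .$$

*Upper bound for $d_t$.* Choose a smooth $u$ with $|\nabla u|_{\omega_t}\le1$ and $|u-d_t(x,\cdot)|\le t$. Put $\bar u=f_*(u\,\omega_t^k)/(t^kV)$. By (2.3) with $\alpha=\omega_t$ and Cauchy–Schwarz,
$$d\bar u\wedge d^c\bar u\le\frac{f_*(\omega_t^{k+1})}{(k+1)t^kV}=\omega_0+t\eta+dd^c\mathcal E,$$
where
$$\mathcal E(y)=\frac1{(k+1)t^kV}\int_{F_y}\phi_t\sum_{j=0}^k\omega_t^j\wedge(t\omega_M)^{k-j}.$$
This is the mean of $\phi_t$ against a probability measure on $F_y$. So $\mathcal E$ obeys the bounds in A(1).

Use $t\eta\le C_1t\beta$ with $C_1$ large, and put $\kappa=1+C_0C_1t$. Then
$$h=\bar u/\sqrt\kappa,\qquad\gamma=(\mathcal E-C_1t\Lambda)/\kappa$$
satisfy the hypotheses of Lemma 6.1. Also $|h-\bar u|\le Ct$.

On each fibre with $\Lambda(y)\le\lambda$, the function $u/\sqrt t$ is admissible. Lemma 3.1(a) with $G=\phi_t/t$ shows that $\bar u(y)$ differs from the $\omega_M^k$-mean of $u$ by at most $C\sqrt t\,\lambda$. By Lemma 3.1(b), it follows that $|u-\bar u|\le C\sqrt t\,\lambda$ on $\{\Lambda\le\lambda\}$ outside a set of $\mu$-measure at most $e^{-\lambda}$.

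Hence for every $s\le t$ there are $z_s\in B$ and $z_s'\in B'$ with
$$d_t(x,x')\le d_s(z_s,z_s')+C\sqrt t\,\lambda^2.$$
Let $s\to0$ along a sequence for which $z_s\to z$ and $z_s'\to z'$. The fibres are connected, so every path in $X^\circ$ from $f(z)$ to $f(z')$ lifts to a path from $z$ to $z'$. By (F2),
$$\limsup d_s(z_s,z_s')\le d_Z(f(z),f(z'))\le d_Z(f(x),f(x'))+2t.$$
This proves A(2). ∎

### Proof of A(3)

*Upper bound.* Let $X_t=\{L\le K\ell\}$ and $M_t=f^{-1}(X_t)$. By (2.2), $M_t$ is $t$-dense in $(M,d_t)$ for a large constant $K$. By A(2), the map $f:M_t\to X_t$ has distortion at most $C\sqrt t\,\ell^2$.

Apply A(2) to a point of $M_{t/2}$ and a point of $M_t$ within $d_t$-distance $t$ of it. This shows that $X_{t/2}$ lies within $d_Z$-distance $C\sqrt t\,\ell^2$ of $X_t$. Summing over $t,t/2,t/4,\dots$ shows that $X_t$ is $C\sqrt t\,\ell^2$-dense in $X^\circ$, and hence in $Z$. So $Z$ is compact and the upper bound holds.

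*Lower bound.* Let $n<m$. Suppose that along a sequence $t\to0$ there are maps $\Psi_t:(M,d_t)\to Z$ of distortion $o(\sqrt t)$.

By A(2) and a diagonal argument, a subsequence converges locally uniformly on $M^\circ$ to $\iota\circ f$, where $\iota:Z\to Z$ preserves distances. Since $Z$ is compact, $\iota$ is onto. Since $X^\circ$ is open and dense in $Z$, the set $\iota(X^\circ)$ meets $X^\circ$.

So there is a small coordinate polydisc $W\Subset M^\circ$, on which $f$ is a projection, such that $\Psi_t(W)$ lies in a fixed compact subset of $X^\circ$ for small $t$.

Fix a small $\varepsilon>0$. By (F2), $W$ contains at least $c\varepsilon^{-2m}t^{-n}$ points that are $\varepsilon\sqrt t$-separated for $d_t$. For small $t$ their images are $\varepsilon\sqrt t/2$-separated in a compact part of a Riemannian $2n$-manifold. So there are at most $C\varepsilon^{-2n}t^{-n}$ of them. The constants do not depend on $\varepsilon$, and for small $\varepsilon$ this is a contradiction. ∎

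## 7. Proof of Theorem B

**Part (3).** By (2.2), every $x\in M$ is within $d_t$-distance $ct^K$ of a point $\hat x$ with $L(\hat x)\le C_K\ell$. By (F1), $d_Z(f(x),f(\hat x))\le\varpi(t^K)$ if $c$ is small. Now apply A(2). In particular, $d_t\to f^*d_Z$ uniformly on $M\times M$.

For the other two parts, choose a nonzero section $s$ of an ample line bundle on $X$ that vanishes on $D$. Choose a smooth metric with $|s|\le1$. Put $w=\log|s|\circ f$ and $S=f^{-1}(D)$. By (F1), $\Delta_{\omega_t}w\ge-C$ and $e^w$ is uniformly Lipschitz for $d_t$.

**Part (1).** The positive measures $\sigma_t=(\Delta_{\omega_t}w+C)\mu$ have mass $C$. Let $\sigma$ be a weak limit of $f_*\sigma_t$ along a sequence $t\to0$.

Fix $x\in S$ and put $y=f(x)$. Let $P_\tau$ be the heat semigroup of $\omega_t$. By Jensen's inequality and Laplacian comparison,
$$P_\tau w(x)\le\log P_\tau(e^w)(x)\le\log(C\sqrt\tau).$$
By Li–Yau, the heat kernel with respect to $\mu$ is at most $C\mu(B_t(x,\sqrt\tau))^{-1}e^{-d_t(x,\cdot)^2/5\tau}$. In particular $P_1w(x)\ge-C\|w\|_1\ge-C$.

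The $RCD(0,2n)$ property gives $\nu(B(y,r))\ge cr^{2n}$ for $r\le1$. Integrate $\partial_\tau P_\tau w(x)$ from $\tau_0$ to $1$, apply the heat kernel bound, and let $t\to0$ using part (3). We obtain
$$\frac12\log\frac1{\tau_0}-C\le C\int_{\tau_0}^1\tau^{-n}\int_Ze^{-d_Z(y,\cdot)^2/5\tau}\,d\sigma\,d\tau .$$
If $\sigma(B(y,r))\le\varepsilon r^{2n-2}$ for all small $r$, the right side is at most $C\varepsilon\log(1/\tau_0)+C_y$. Letting $\tau_0\to0$ forces $\varepsilon\ge c$. Hence
$$\limsup_{r\to0}r^{2-2n}\sigma(B(y,r))\ge c\qquad\text{for every }y\in D,$$
with $c$ independent of $y$. The Vitali covering lemma gives $\mathcal H^{2n-2}(D)\le C\sigma(Z)<\infty$.

**Part (2).** It suffices to treat small $r$. Let $x\in S$ and $B=B_t(x,r)$. We first show that the mean oscillation of $w$ on $B$ is at least $c$.

By (F1), on $B$ we can write $w=\log|g|+\text{const}+O(r)$. Here $g$ is holomorphic, $g(x)=0$, and $\operatorname{av}_B\log|g|=0$. If $\operatorname{av}_B|\log|g||>1$ we are done. Otherwise the mean value inequality gives $|g|\le C$ on $B_t(x,r/2)$. The gradient estimate for harmonic functions then gives $|g|\le e^{-1}$ on $B_t(x,cr)$. By Bishop–Gromov, $\operatorname{av}_B|\log|g||\ge c$, as required.

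Put $\hat w=\max(w,K\log r)$. Since $e^{-cw}$ is integrable, $\|\hat w-w\|_1\le r^{2m+1}$ for a large constant $K$. By (2.2), $\hat w$ also has mean oscillation at least $c$ on $B$. The Poincaré inequality gives
$$\mu(B)\le Cr^2\int_B|\nabla\hat w|^2d\mu.$$
Since $\Delta\hat w\ge-C$, we have $\int_M|\nabla\hat w|^2d\mu\le C\operatorname{osc}\hat w\le C\log(1/r)$.

Sum over a maximal disjoint family of such balls and use volume doubling. This gives
$$\mu\{d_t(\cdot,S)<r\}\le Cr^2\log(1/r),$$
uniformly in $t$. Letting $t\to0$ proves (2). ∎
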